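\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setlist{nosep}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\rH}{\mathrm H}
\newcommand{\Eu}{\mathsf{Eu}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
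\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The L\"uroth problem for conic bundles]{A quantum connection approach to the L\"uroth problem for conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a threefold which is rational over a field $k$ of characteristic zero can be fibered in conics only over a $k$-rational surface. The proof finds a Galois-invariant factor of the quantum cohomology of the base inside that of the total space, with no hypothesis on the degenerate fibers. Applications include the rationality of the base of every Mori fiber space birational to $\PP^3_k$, and of every quotient of a $k$-rational threefold by a connected linear algebraic group.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero and let $X$ be a $k$-rational variety of dimension $n$. Let $f\colon X\dashrightarrow S$ be a \emph{conic bundle}, by which we mean a dominant rational map whose generic fiber is birational to a smooth conic. In terms of function fields,
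\[
k(x_1,\dots,x_n)=k(S)(u,v),\qquad u^2-av^2=b,\qquad a,b\in k(S)^\times .
\]
The base is $k$-unirational, which leads to the following form of the L\"uroth problem.
\begin{quote}
\textbf{Question.} Is the base of a $k$-rational conic bundle $k$-rational?
\end{quote}

For $n=2$ the answer is yes, by L\"uroth's theorem. For $n=3$ and $k$ algebraically closed it is yes by Castelnuovo's theorem, but that theorem fails over other fields, even for stably rational surfaces. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS} found irrational surfaces $S$ over $\Q$ with $S\times\PP^3$ rational, and Shepherd-Barron \cite{SB} showed that $S\times\PP^2$ is already rational. Tschinkel and Zhang \cite{TZ} give further stably rational examples. So the answer is negative for at least one of $n=3$ and $n=4$, and stable birational invariants cannot give a positive answer for $n=3$. Intermediate Jacobians obstruct the $k$-rationality of many conic bundles over $\PP^2$ \cite{BW,FJSVV}, but a conic bundle over an irrational surface may have no odd cohomology. To our knowledge, the case $n=3$ has remained open. We settle it.

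\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic zero and let $X\dashrightarrow S$ be a conic bundle over a surface. If $X$ is $k$-rational, then $S$ is $k$-rational.
\end{theorem}

The statement is false for $n=4$, and it is false for fibrations of threefolds in curves of arbitrary genus (Example~\ref{ex:sharp}).

\medskip

Our obstruction comes from the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blowup formula \cite{Iri}. Deform the quantum product of $X$ generically, using only classes defined over $k$, and consider multiplication by the Euler field. An eigenvalue has \emph{type} $(m,b)$ if its multiplicity is $m$ on the classes defined over $k$ and $b$ on the odd cohomology. A $k$-rational threefold has no eigenvalue of type $(2,0)$. We prove (Theorem~\ref{thm:criterion}) that this type occurs whenever $X$ is a conic bundle over a minimal geometrically rational surface $S$ with $K_S^2\leq4$.

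If the generic conic is split, the Question is Zariski's cancellation problem, and the projective-bundle formula of Iritani and Koto \cite{IK} compares $X$ with $S$. That formula is used in \cite{CCKKM} to prove that the product of a complex cubic threefold with $\PP^1$ is irrational; see also \cite{GX}. It does not apply to a non-split conic, and this case is the subject of the paper. The closest earlier work is the proof of Shokurov's conjecture by Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ}. For a standard conic bundle over $\C$ with discriminant $\Delta$, they split the even part of the vertical quantum algebra into two copies of $\rH^*(S)$. They then show that one copy, governed by $2K_S+\Delta$, stays local when this divisor is nef. We use the other copy. We need it over a minimal surface, where there is in general no standard model.

To prove Theorem~\ref{thm:criterion}, we first show that this copy of $\rH^*(S)$ splits off for every smooth model of the conic bundle, flat or not (Proposition~\ref{prop:principal}). The reason is the positivity of a count of sections, of the kind introduced by Seidel \cite{Sei}. We then show that, to leading order, horizontal curves deform it into the quantum cohomology of $S$ (Proposition~\ref{prop:limit} and Lemma~\ref{lem:lines}). Finally, we check that the relevant double eigenvalue of $S$ survives the higher-order terms. Here we use the principle that a cyclic factor found on the small locus is already generic, due to Carazolli, Cavenaghi, Katzarkov, Kontsevich and Martins \cite{CCKKM}, after \cite[Rem.~3.14]{KKPY}. The variant we need is proved in Appendix~\ref{app}.

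Section~\ref{sec:applications} contains applications to Mori fiber spaces and to fields of invariants, together with explicit examples.

\section{Basics on quantum cohomology over a field}\label{sec:basics}

In this section $k$ is a subfield of $\C$, and $\Gamma=\operatorname{Gal}(\bar k/k)$.

\subsection{Classes defined over $k$}
For a smooth projective $k$-variety $W$, write $\rH^*(W)$ for the rational cohomology of $W(\C)$, and $(\ ,\ )$ for the Poincar\'e pairing. We only meet varieties of dimension at most three with $h^{2,0}=0$. Their even cohomology is spanned by algebraic cycles. So $\Gamma$ acts on it through a finite quotient, preserving the Gromov--Witten invariants. Put
\[
H_k(W):=\rH^{\mathrm{ev}}(W)^\Gamma .
\]
Let $T_i$ be a homogeneous basis of the part of $H_k(W)$ of degree different from $2$, and put $\tau=\sum t_iT_i$. Let $\Lambda_W=\Q[[q]][[t_i]]$. Here the monomials $q^d$ are indexed by effective curve classes, and two classes are identified if they have the same degree on every divisor class in $H_k(W)$. The quantum product and the Euler field are
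\[
(a\star b,c)=\sum_{d,n}\frac{q^d}{n!}\langle a,b,c,\tau,\dots,\tau\rangle_{0,n+3,d},
\qquad
\Eu=c_1(W)+\sum_i\Bigl(1-\frac{\deg T_i}2\Bigr)t_iT_i .
\]
Then $H_k(W)\otimes\Lambda_W$ is a commutative algebra, and $\rH^\odd(W)\otimes\Lambda_W$ is a module over it. The \emph{small} product is the restriction to $\tau=0$.

Each $a\in H_k(W)$ defines a derivation $\partial_a$ of $\Lambda_W$, with $\partial_{T_i}=\partial/\partial t_i$ and $\partial_Dq^d=(D\cdot d)q^d$ for a divisor class $D$. Let $\Gr$ act on $\rH^j(W)$ by $(j-\dim W)/2$. Flatness of the quantum connection gives
\begin{equation}\label{eq:flat}
\partial_a(\Eu\star)=a\star{}+[a\star,\Gr].
\end{equation}

\subsection{Generic factors and blowups}

\begin{definition}
A \emph{generic factor} of $W$ is a generalized eigenspace of $\Eu\star$ on $H_k(W)$, over an algebraic closure of the fraction field of $\Lambda_W$. Its \emph{type} is $(m,b)$, where $m$ is its dimension and $b$ is the multiplicity of the same eigenvalue on $\rH^\odd(W)$.
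\end{definition}

\begin{theorem}[{\cite[Thm.~4.5 and \S5]{KKPY}}]\label{thm:blowup}
Let $Z\subset W$ be a smooth closed $k$-subvariety of codimension $c\geq2$. The multiset of types of the generic factors of $\operatorname{Bl}_ZW$ is the union of the multiset for $W$ and $c-1$ copies of the multiset for $Z$.
\end{theorem}

This is the blowup relation for the motivated atoms of \cite{KKPY}, of which we retain only two numerical invariants; see \cite{Iri,Iri2} for the underlying isomorphism. In \cite{KKPY} the eigenspaces are taken at a general point of a non-Archimedean domain. Nonzero series define nonzero functions on that domain, so the types are the same.

\begin{corollary}\label{cor:obstruction}
A smooth projective $k$-rational threefold has no generic factor of type $(2,0)$.
\end{corollary}
\begin{proof}
All generic factors of $\PP^3$, of a closed point, and of an irreducible curve with geometric components of genus zero have type $(1,0)$. Any other irreducible curve has a single generic factor, of type $(2,b)$ with $b>0$. Now apply weak factorization over $k$ \cite[Thm.~0.3.1]{AKMW} and Theorem~\ref{thm:blowup}.
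\end{proof}

\section{The vertical product}\label{sec:vertical}

In this section we work over $\C$. A \emph{conic fibration} is a morphism $f\colon X\to S$ from a smooth projective threefold onto a smooth projective rational surface, with general fiber $\PP^1$. It need not be flat. We omit $f^*$ from the notation, write cup products by juxtaposition, and put $X_U=f^{-1}(U)$. Let $p\in\rH^4(S)$ be the point class, let $\varphi$ be the class of a smooth fiber, and set
\[
H=c_1(S),\qquad h=c_1(X)-H.
\]
From now on, cohomology has coefficients in the ordered field $\Bbbk=\bigcup_N\mathbb R((T^{1/N}))$, in which a series is positive if its leading coefficient is.

Fix an ample $\Q$-divisor $\omega$ on $X$, and put $s=T^{\omega\cdot\varphi/2}$. For a curve class $\beta$ on $S$, define
\[
\langle a_1,\dots,a_n\rangle_\beta:=\sum_{f_*d=\beta}T^{\omega\cdot d}\langle a_1,\dots,a_n\rangle_{0,n,d}\in\Bbbk .
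\]
The \emph{vertical product} is given by $(a\circ b,c)=\langle a,b,c\rangle_0$. It counts stable maps contained in fibers, and therefore has the following properties.
\begin{enumerate}[label=(V\arabic*)]
\item It is $\rH^*(S)$-bilinear. In particular, $u\circ a=ua$ for $u\in\rH^*(S)$.
\item The operator $a\circ(-)$ is induced by a Borel--Moore class on $X\times_SX$, hence by a finite sum of morphisms $Rf_*\Bbbk\to Rf_*\Bbbk[j]$ \cite[\S8.6]{CG}. Thus the product is defined on $\rH^*(X_U)$ for $U\subset S$ open, and on cohomology with supports in a fiber. It is associative there, depends only on $(X_U,\omega)$, and is compatible with the usual long exact sequences.
\item If $C$ is a smooth curve or a point and $C\to S$ is transverse to $f$, then restriction to $X\times_SC$ preserves vertical products. This is base change for virtual classes.
\end{enumerate}

The quantum cohomology of a smooth fiber is $\Bbbk[h]/(h^2-4s^2)$. Restricting to it and setting $h=2s$ defines a character $\theta$ of the vertical algebra.

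\begin{definition}
The \emph{principal idempotent} $\eta\in\rH^*(X)$ is the primitive idempotent of the vertical algebra with $\theta(\eta)=1$.
\end{definition}

It restricts to $\frac12(1+h/2s)$ on a smooth fiber, so that $\int_X\eta p=1/2s$.

\subsection{Ruled surfaces}
Let $\Sigma\to\PP^1$ be obtained from a Hirzebruch surface by $n$ blowups. We define $\omega$, $\varphi$, $s$, $\circ$, $\eta$ as above, and put $h=c_1(\Sigma)-2\varphi$. Let $E_i$ be the total transforms of the exceptional curves, and let $E_i'=\varphi-E_i$. These are exactly the integral classes $E$ with $E\cdot\varphi=0$, $E^2=-1$ and $E\cdot h=1$. Set
\[
\omega_0=\omega-\tfrac12(\omega\cdot\varphi)h,\qquad \nu_i=T^{\omega_0\cdot E_i},\qquad R_i=E_i-\tfrac12\varphi .
\]

\begin{lemma}\label{lem:ruled}
\leavevmode
\begin{enumerate}
\item The generalized $2s$-eigenspace of $h\circ(-)$ has basis $\eta,\eta\varphi$, and $h\circ\eta=2s\eta$.
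\item We have
\begin{equation}\label{eq:sections}
2s\sum_{d\cdot\varphi=1}T^{\omega\cdot d}\langle\eta\varphi\rangle_{0,1,d}
=T^{\omega_0\cdot h/2}\prod_{i=1}^n\bigl(\nu_i^{1/2}+\nu_i^{-1/2}\bigr).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By deformation invariance, we may compute the invariants on the blowup of $\FF_0$ or $\FF_1$ at very general points.

(i) The nonzero vertical classes that contribute are $E_i$, $E_i'$ and $\varphi$, each with invariant one. Hence
\begin{equation}\label{eq:ruled}
h\circ h=4s^2-n\,\pt+s\sum_i(\nu_iE_i+\nu_i^{-1}E_i'),\qquad
h\circ R_i=s(\nu_i^{-1}E_i'-\nu_iE_i).
\end{equation}
The quotient by the ideal $(\varphi)$ has basis $1,h,R_1,\dots,R_n$. On it, $h\circ(-)$ has eigenvalues $2s$, $-2s$ and $-s(\nu_i+\nu_i^{-1})$. Only the first is positive, so it is simple, and its factor in $\rH^*(\Sigma)$ is $\Bbbk[\varphi]/(\varphi^2)$. In this factor $\pt=h\varphi/2=s\varphi$, and $R_i$ is a multiple of $\varphi$. The second relation in \eqref{eq:ruled} gives $E_i=\varphi/(1+\nu_i)$, so $\nu_iE_i+\nu_i^{-1}E_i'=\varphi$. The first then reads $h\circ h=4s^2$, and so $h=2s$.

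(ii) We have $2s\eta\varphi=s\varphi+\pt$, so only classes of anticanonical degree one or two contribute. Since the points are very general, every section has self-intersection at least $-1$. We therefore count the sections with $d^2=-1$, with weight $s$, and those with $d^2=0$ through a general point, with weight $1$. Either kind contributes $T^{\omega_0\cdot d}$.

Contracting one component in each singular fiber gives $\FF_1$ or $\FF_0$. This shows that, for each of the $2^n$ choices, exactly one of the counted sections misses the contracted curves. Modulo $\varphi$, the classes of these sections are $\frac12h+\sum\pm\frac12R_i$. Since $\omega_0\cdot\varphi=0$, summing gives \eqref{eq:sections}.
\end{proof}

\subsection{Curves through general points}
We return to a conic fibration, and use standard properties of free rational curves \cite[II.3]{Kol}. Their classes are nef, and they span $\rH^2(S)$, by induction on the number of blowups. The evaluation map of a complete family of free curves is smooth. So a general member $\PP^1\to S$ avoids any given finite set, and is transverse to $f$ and to the curves $\Delta_j$ over which $f$ degenerates. The surface $\Sigma=X\times_S\PP^1$ is then as in Lemma~\ref{lem:ruled}, and $h$ restricts to the class of the same name.

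Group the product in \eqref{eq:sections} by singular fibers. The fiber over a general point of $\Delta_j$ contributes a factor $\kappa_j>0$ that depends only on $j$. If the curve has class $\beta$, the right side of \eqref{eq:sections} is thus
\begin{equation}\label{eq:chi}
\chi(\beta):=T^{\frac12\int_X\omega_0h\beta}\prod_j\kappa_j^{\Delta_j\cdot\beta}.
\end{equation}
This formula defines a homomorphism $\chi\colon\Pic(S)\to\Bbbk_{>0}$.

We call a monoid $M$ of curve classes on $S$ \emph{admissible} in two cases: $S$ is a del Pezzo surface and $M$ consists of all effective classes, or $S\to\PP^1$ is a morphism whose fibers are reduced conics and $M$ consists of the effective classes contained in fibers. In both cases $H\cdot\beta>0$ for $0\neq\beta\in M$. Let $N_\beta$ be the genus-zero invariant of $S$ with $H\cdot\beta-1$ point insertions.

\begin{lemma}\label{lem:count}
Let $M$ be admissible and let $0\ne\beta\in M$.
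\begin{enumerate}
\item If $j$ of the classes $a,b,c$ lie in $p\,\rH^*(X)$, then $\langle a,b,c\rangle_\beta=0$ unless $H\cdot\beta\geq j+1$.
\item Suppose that $j\geq1$ of the classes $u,v,w\in\rH^*(S)$ equal $p$, that the others are divisor classes, and that $H\cdot\beta=j+1$. Then
\[
2s\,\langle\eta u,v,w\rangle_\beta=\chi(\beta)\,\langle u,v,w\rangle^S_{0,3,\beta}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
An irreducible rational curve through $i\geq1$ general points of $S$ has $H$-degree at least $i+1$. Every component of a curve of class $\beta$ has positive $H$-degree. This proves (i). It also shows that, when $H\cdot\beta=j+1$, a $j$-pointed stable map of class $\beta$ through $j$ general points is irreducible and birational onto its image. It is a general member of a $j$-dimensional family of free curves. By generic smoothness, the point conditions cut out $N_\beta$ such curves transversally.

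Let $\mathcal C\to\mathcal M$ be the universal curve over a small neighborhood of one of them in $\overline{\mathcal M}_{0,0}(S,\beta)$. Then $X\times_S\mathcal C\to\mathcal M$ is a smooth family of surfaces $\Sigma$. A stable map to $X$ lying over $\mathcal M$ is the same as a stable map to one of these surfaces, of degree one over $\PP^1$. The two obstruction theories agree, because $T_{\mathcal C/S}$ has no cohomology on the fibers of $\mathcal C\to\mathcal M$. So each of the $N_\beta$ curves contributes an invariant of its surface $\Sigma$, in which $p$ is replaced by $\varphi$ and a divisor class $D$ by $(D\cdot\beta)\varphi$. The divisor equation and \eqref{eq:sections} give (ii).
\end{proof}

\subsection{The principal factor}
Every point of a smooth projective rational surface has a Zariski neighborhood isomorphic to an open subset of $\mathbb A^2$. The next lemma therefore lets us move local questions to a convenient base.

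\begin{lemma}\label{lem:transplant}
Let $V$ be a Zariski open subset of both $S$ and another smooth projective surface $S'$. There are a conic fibration $X'\to S'$ with $X'_V=X_V$ and an ample $\Q$-divisor $\omega'$ that differs from $\omega$ on $X_V$ by a pullback from $V$.
\end{lemma}
\begin{proof}
Embed $X$ in $\PP^N$ by $m\omega$. Take the closure of $X_V$ in $\PP^N\times S'$, and resolve it by blowups away from $X_V$. Let $\omega'$ be the sum of $\frac1m\cO(1)$, an ample class from $S'$, and a small multiple of a relatively ample exceptional divisor.
\end{proof}

The two vertical products agree over $V$.

\begin{proposition}\label{prop:principal}
For every Zariski open subset $V\subset S$, the map
\[
\rH^*(V)\longrightarrow\eta\circ\rH^*(X_V),\qquad u\longmapsto\eta u,
\]
is an isomorphism of algebras. Moreover, $h\circ\eta\in2s\eta+\Bbbk\,\eta p$.
\end{proposition}
\begin{proof}
The map is multiplicative by (V1). For $U\subset S$ open in the classical topology, put $A(U)=\eta\circ\rH^*(X_U)$. Call $U$ \emph{good} if $\rH^*(U)\to A(U)$ is bijective, and call a point $o$ \emph{good} if $\eta\circ\rH^*(X_o)=\Bbbk\eta$. The good points form a constructible set.

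Triangulate $S$ compatibly with $V$ and with the sheaves $R^if_*\Bbbk$. The open star of a simplex is good if the interior points of the simplex are, and a nonempty intersection of open stars is an open star. By (V2) and Mayer--Vietoris, an open union of open simplices is good if all its points are. So the first assertion follows once every point is shown to be good.

\smallskip\noindent\emph{Step 1: all but finitely many points are good.}
Points with smooth fiber are good. Given $\Delta_j$, choose a general free curve that meets it, and let $\Sigma$ be the surface over this curve. By (V3), $\eta|_\Sigma$ is a nonzero idempotent on which $h-2s$ acts nilpotently. Hence it is the idempotent of Lemma~\ref{lem:ruled}(i). For $o$ on the curve, the restriction $\rH^*(\Sigma)\to\rH^*(X_o)$ is surjective and kills $\varphi$. Thus a general point of $\Delta_j$ is good.

\smallskip\noindent\emph{Step 2: a consequence of a bad point.}
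Suppose that a vertex $o$ is not good, and let $U$ be its open star. Put $B=\eta\circ\rH^*_{X_o}(X)$, and let $\varpi\in B$ be the product of $\eta$ with the local class of $o$. Its image in $\rH^*(X)$ is $\eta p\neq0$. Compare the exact sequences
\[
\rH^*_o(U)\to\rH^*(U)\to\rH^*(U\setminus o),\qquad B\to A(U)\to A(U\setminus o).
\]
Since $U\setminus o$ is good, we get $B/\Bbbk\varpi\cong A(U)/\Bbbk\eta\neq0$. The image of $B$ in $A(U)$ is killed by $\theta$, so $B/\Bbbk\varpi$ maps isomorphically onto $\ker\theta\subset A(U)$.

Poincar\'e duality pairs $B$ and $A(U)$ perfectly, and $(\varpi,a)=\theta(a)/2s$. It follows that the intersection form on $B/\Bbbk\varpi$ is nondegenerate. In particular, $B$ injects into the maximal ideal of the local algebra $A(S)$, and so it is nilpotent. Choose $a\in B\setminus\Bbbk\varpi$ with $a\circ B\subset\Bbbk\varpi$, and then $b\in B$ with $(a,b)\neq0$. Since $\int a\circ b=(a,b)$, we may rescale $b$ so that
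\begin{equation}\label{eq:ab}
a\circ b=\varpi .
\end{equation}

\smallskip\noindent\emph{Step 3: the relation \eqref{eq:ab} is impossible.}
It holds in cohomology with supports in $X_o$. By Lemma~\ref{lem:transplant}, we may therefore assume that $S=\PP^1\times\PP^1$. The image of $\varpi$ is still $\eta p$, since both are the pushforward of $\frac12(1+h/2s)$ from a smooth fiber. Let $F$ and $G$ be the two rulings. The class $F$ is not a sum of two nonzero effective classes, so the WDVV equation in degree $F$ reads
\[
\langle a\circ b,G,G\rangle_F+\langle a,b,G\circ G\rangle_F
=\langle a\circ G,b,G\rangle_F+\langle a,G,b\circ G\rangle_F .
\]
By (V1), $G\circ G=0$. Also $a\circ G=b\circ G=0$, because $a$ and $b$ are supported over a point. Hence $\langle\eta p,G,G\rangle_F=0$. But Lemma~\ref{lem:count}(ii) shows that this number is $\chi(F)/2s>0$. So every point is good.

\smallskip
We can now write $h\circ\eta=\eta(2s+D+cp)$ with $D\in\rH^2(S)$ and $c\in\Bbbk$. Restrict to the surface over a general free curve of class $\beta$. Lemma~\ref{lem:ruled}(i) gives $D\cdot\beta=0$. These classes span $\rH^2(S)$, so $D=0$.
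\end{proof}

\section{Horizontal curves and an irrationality criterion}\label{sec:criterion}

\subsection{The leading order}
Let $f$ be a conic fibration and let $M$ be admissible. Over the ring $\cO=\Bbbk[Q^\beta:\beta\in M][[\eps]]$, consider the product
\begin{equation}\label{eq:star}
(a\star b,c)=\sum_{\beta\in M}Q^\beta\eps^{H\cdot\beta}\langle a,b,c\rangle_\beta .
\end{equation}
It is associative, because $M$ is a face of the effective monoid. Modulo $\eps$ it is the vertical product, so $\eta$ lifts uniquely to an even idempotent $e\in\rH^*(X)\otimes\cO$. For $u\in\rH^{2i}(S)$, put
\[
\bar u:=\eps^{-i}\,e\star u,
\]
and let $\cA$ be the $\cO$-span of these elements.

\begin{proposition}\label{prop:limit}
\leavevmode
\begin{enumerate}
\item $\cA$ is an $\cO$-algebra with unit $e$, and $u\mapsto\bar u$ identifies it with $\rH^*(S)\otimes\cO$ as a module. After inverting $\eps$, it is the whole factor cut out by $e$. In particular, $e\star\rH^\odd(X)=0$.
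\item $e\star(c_1(X)-2s)\in\eps\bar H+\eps^2\cA$.
\item There are $n_\beta\in\Bbbk$ such that, for divisor classes $u$ and $v$, the product $\bullet$ of $\cA/\eps\cA$ satisfies
\begin{equation}\label{eq:limit}
\begin{aligned}
u\bullet v&=(u\cdot v)p+\sum_{H\cdot\beta=1}n_\beta Q^\beta(u\cdot\beta)(v\cdot\beta)\beta
+\sum_{H\cdot\beta=2}n_\beta Q^\beta(u\cdot\beta)(v\cdot\beta),\\
u\bullet p&=\sum_{H\cdot\beta=2}n_\beta Q^\beta(u\cdot\beta)\beta+\sum_{H\cdot\beta=3}n_\beta Q^\beta(u\cdot\beta).
\end{aligned}
\end{equation}
If $H\cdot\beta\geq2$, then $n_\beta=\chi(\beta)N_\beta$. If $H\cdot\beta=1$, then $2s\langle\eta u\rangle_\beta=n_\beta(u\cdot\beta)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $I^0=\rH^*(X)$, $I^2=pI^0$ and $I^1=(I^2)^\perp$. These are ideals of the vertical algebra, and $I^1$ consists of the classes that vanish on a smooth fiber. The lattice
\[
\cL=\sum_{i=0}^2\eps^{-i}I^i\otimes\cO
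\]
is self-dual for the pairing $[a,b]=2s\eps^2(a,b)$. Let $\Phi(a,b,c)$ be the part of \eqref{eq:star} with $\beta\neq0$. For $a\in I^0$, $b\in\eps^{-i}I^i$ and $c\in\eps^{-j}I^j$, Lemma~\ref{lem:count}(i) gives
\[
\eps^2\Phi(a,b,c)\in\eps^{3-\min(i,1)-\min(j,1)}\cO .
\]
Consequently, for $a\in I^0$,
\begin{equation}\label{eq:estimate}
a\star b-a\circ b\in\eps\cL\quad(b\in\cL),\qquad
a\star b-a\circ b\in\eps^2\cL\quad(b\in I^0).
\end{equation}
Thus $e\star(-)$ is a self-adjoint projector of $\cL$, congruent to $\eta\circ(-)$ modulo $\eps$, and $\bar u\equiv\eps^{-i}\eta u$ modulo $\eps\cL$. By Proposition~\ref{prop:principal} and Nakayama's lemma, $u\mapsto\bar u$ identifies $\rH^*(S)\otimes\cO$ with $e\star\cL$. So $\cA=e\star\cL$. The pairing $[\ ,\ ]$ is perfect on $\cA$, and reduces to the Poincar\'e pairing of $S$.

Let $u,v,w\in\rH^*(S)$ have positive degrees $2i,2j,2l$. Then
\begin{equation}\label{eq:triple}
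[\bar u\star\bar v,\bar w]=2s\,\eps^{2-j-l}\bigl((\bar u,vw)+\Phi(\bar u,v,w)\bigr).
\end{equation}
The right side lies in $\cO$ even when $\bar u$ is replaced by an arbitrary element of $\cL$. For the first term this holds because $vw\in I^2$, and $vw=0$ unless $j=l=1$. For the second it follows from Lemma~\ref{lem:count}(i). Hence $\cA$ is closed under multiplication, which proves (i).

For the same reason, we may replace $\bar u$ by $\eps^{-i}\eta u$ when reducing \eqref{eq:triple} modulo $\eps$. Since $uvw=0$, the result is
\[
\sum_{H\cdot\beta=i+j+l-2}2s\,Q^\beta\langle\eta u,v,w\rangle_\beta .
\]
Lemma~\ref{lem:count}(ii) evaluates the terms with $H\cdot\beta\geq2$. If $H\cdot\beta=1$, the coefficient of $Q^\beta$ is $2s\langle\eta u\rangle_\beta(v\cdot\beta)(w\cdot\beta)$. It is symmetric in $u,v,w$, so $\langle\eta u\rangle_\beta$ is proportional to $u\cdot\beta$. This proves (iii).

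Finally, Proposition~\ref{prop:principal} and \eqref{eq:estimate} give $(h-2s)\star\eta\in\eps^2\cL$. The element $e\star\eta$ is congruent to $e$ modulo $\eps\cA$, so it is a unit of $\cA$. Therefore $e\star(h-2s)\in\eps^2\cA$, which is (ii).
\end{proof}

Curves of $H$-degree one do not move, and they may lie in the discriminant. We recover their coefficients from associativity.

\begin{lemma}\label{lem:lines}
\leavevmode
\begin{enumerate}
\item Let $S$ be $\FF_1$ or a del Pezzo surface of degree at most four, and let $M$ consist of all effective classes. Then $n_\beta=\chi(\beta)N_\beta$ also holds when $H\cdot\beta=1$.
\item Let $M$ come from $S\to\PP^1$, and let $F=L+L'$ be a singular fiber. Then $n_L>0$ and $n_Ln_{L'}=\chi(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $H\cdot\beta=3$. Comparing the coefficients of $Q^\beta$ in $(u\bullet v)\bullet w$ and $(u\bullet w)\bullet v$ gives
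\begin{multline}\label{eq:wdvv}
n_\beta\bigl((u\cdot v)(w\cdot\beta)-(u\cdot w)(v\cdot\beta)\bigr)\\
+\sum_{\alpha+\gamma=\beta}n_\alpha n_\gamma(u\cdot\alpha)(\alpha\cdot\gamma)
\bigl((v\cdot\alpha)(w\cdot\gamma)-(w\cdot\alpha)(v\cdot\gamma)\bigr)=0,
\end{multline}
where $H\cdot\alpha=1$ and $H\cdot\gamma=2$. The effective classes of degree one are the $(-1)$-curves and, if $H^2=1$, the class $H$.

Given a $(-1)$-curve $L$, choose a birational morphism $S\to\PP^2$ that contracts it, and let $\ell$ be the pullback of a line. Take $\beta=w=\ell$ and $u=v=L$. In a nonzero term of the sum, $\gamma$ is nef and $L\cdot\alpha=-L\cdot\gamma\neq0$. So $L\cdot\alpha<0$, which forces $\alpha=L$. We obtain $n_\ell=n_Ln_{\ell-L}$. Since $N_\ell=N_{\ell-L}=1$, this gives $n_L=\chi(L)$.

If $H^2=1$, take $\beta=H+\gamma$, where $\gamma$ is the class of a conic. For general $u,v,w$, the coefficient of $n_H$ in \eqref{eq:wdvv} is nonzero. The numbers $\chi(\beta)N_\beta$ satisfy the same equation, and agree with the $n_\beta$ for all other classes. Hence $n_H=\chi(H)N_H$.

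(ii) The coefficient of $Q^F$ in $(L\bullet L)\bullet H-(L\bullet H)\bullet L$ is $2(n_Ln_{L'}-n_F)F$. So $n_Ln_{L'}=n_F=\chi(F)$.

For the sign, contract $L$ and choose coordinates near its image. This identifies a Zariski neighborhood $V$ of $L$ with a neighborhood of the exceptional curve of $\FF_1$. Let $X'\to\FF_1$ be given by Lemma~\ref{lem:transplant}. By Proposition~\ref{prop:principal}, the principal idempotents of $X$ and $X'$ both restrict to the primitive idempotent of $\rH^*(X_V)$ belonging to $\theta$. All stable maps that contribute to $n_L=-2s\langle\eta L\rangle_L$ lie over $L$. So the numbers $n_L$ for $X$ and for $X'$ differ by a power of $T$. The one for $X'$ is positive by (i).
\end{proof}

\subsection{Minimal surfaces}
Let $k\subset\C$ again. A minimal geometrically rational surface $S$ over $k$ is either a del Pezzo surface of Picard rank one, or has Picard rank two and is fibered in conics over a curve of genus zero \cite{Isk79}. In the second case there are $r=8-K_S^2$ singular geometric fibers, and the two components of each are exchanged by some element of $\Gamma$.

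\begin{theorem}\label{thm:criterion}
Let $S$ be a minimal geometrically rational surface over $k$ with $K_S^2\leq4$. Let $X$ be a smooth projective threefold over $k$, with a morphism $f\colon X\to S$ whose generic fiber is a smooth conic. Then $X$ has a generic factor of type $(2,0)$. In particular, $X$ is not $k$-rational.
\end{theorem}
\begin{proof}
Choose $\omega$ defined over $k$. Then $\eta$, $\chi$ and the function $\beta\mapsto n_\beta$ are $\Gamma$-invariant. Set all $Q^\beta$ equal to $1$. The idempotent $e$ becomes invariant, and the $\Bbbk[[\eps]]$-algebra $\cA^\Gamma$ is identified with $H_k(S)\otimes\Bbbk[[\eps]]$ as a module. In each case below we find a factor to which Proposition~\ref{prop:generic} applies. The last assertion then follows from Corollary~\ref{cor:obstruction}.

\smallskip\noindent\emph{Picard rank one.}
A class orthogonal to $H$ has orbit sum zero, and the group $\Bbbk_{>0}$ is torsion-free. Hence $\chi(\beta)=c^{H\cdot\beta}$ for some $c>0$. Put $\delta=K_S^2$ and $m_j=\sum_{H\cdot\beta=j}N_\beta$. By \eqref{eq:limit} and Lemma~\ref{lem:lines}(i), the three-dimensional algebra $\cA^\Gamma/\eps\cA^\Gamma$ is generated by $H/c$, whose minimal polynomial is
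\[
x^3-(m_1/\delta)x^2-8m_2x-3\delta m_3 .
\]
The invariants of del Pezzo surfaces \cite{GP} give
\[
\begin{array}{c|c|c|c|c}
\delta&m_1&m_2&m_3&\text{polynomial}\\ \hline
4&16&10&16&(x-12)(x+4)^2\\
3&27&27&84&(x-21)(x+6)^2\\
2&56&138&1248&(x-52)(x+12)^2\\
1&252&5130&446400&(x-372)(x+60)^2
\end{array}
\]
Put $z=\eps^{-1}e\star(c_1(X)-2s)$. By Proposition~\ref{prop:limit}(ii), $z\equiv\bar H$ modulo $\eps$. So $z$ generates $\cA^\Gamma$, and $\bar H=z+\eps g(z)$ for a polynomial $g$ over $\Bbbk[[\eps]]$. The eigenvalues $z_i$ of $z$ are Puiseux series in $\eps$ of nonnegative order. Lemma~\ref{lem:characters}, applied to the direction $H$, gives
\[
\eps\frac{d}{d\eps}(2s+\eps z_i)=\eps\bigl(z_i+\eps g(z_i)\bigr),
\qquad\text{that is,}\qquad \frac{dz_i}{d\eps}=g(z_i).
\]
Let $z_1,z_2$ be the two eigenvalues that reduce to the double root. The order of $d(z_1-z_2)/d\eps$ is then at least the order of $z_1-z_2$. This is impossible for a nonzero series of positive order, so $z_1=z_2$.

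The corresponding factor over $\Bbbk((\eps))$ is $\Bbbk((\eps))[z]/(z-z_1)^2$. It is generated by $H$, because $1+\eps g'(z_1)\neq0$, and it kills $\rH^\odd(X)$. Proposition~\ref{prop:generic} applies with $D=H$.

\smallskip\noindent\emph{Picard rank two.}
Let $M$ consist of the classes contained in fibers of the conic fibration of $S$, and let $F$ be the fiber class. For each singular fiber $L+L'$ we have $n_L=n_{L'}$. By Lemma~\ref{lem:lines}(ii), all these numbers equal the positive square root $c$ of $\chi(F)$. Put $u=H-2F$. By \eqref{eq:limit},
\[
F\bullet F=0,\qquad F\bullet u=2p,\qquad u\bullet u=4c^2+crF-rp .
\]
So $\cA^\Gamma/\eps\cA^\Gamma$ is a product of two copies of $\Bbbk[F]/(F^2)$, in which $u=2c$ and $u=-2c-\frac r2F$, respectively. Lift the unit of the second copy to an idempotent $e'\in\cA^\Gamma$. After inverting $\eps$, its factor has basis $e'$, $e'\star F$. We have $F\star F=0$, since $F$ has degree zero on $M$. By Proposition~\ref{prop:limit}(ii),
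\begin{equation}\label{eq:gamma}
e'\star c_1(X)=\alpha e'+\gamma\,e'\star F,\qquad \gamma\in2-\tfrac r2+\eps\Bbbk[[\eps]].
\end{equation}

We now include all effective classes $\beta$ in \eqref{eq:star}, with weight $\eps^{H\cdot\beta}y^{F\cdot\beta}$. Since $H+NF$ is ample for large $N$, this gives the small quantum product of $X$ over $\Bbbk((\eps))[[y]]$. At $y=0$ it is the previous product. The idempotent $e'$ lifts. Its factor still has basis $e'$, $e'\star F$ and kills $\rH^\odd(X)$, and $\alpha,\gamma$ become power series in $y$.

Suppose that this factor has two distinct characters $\theta_1,\theta_2$, with values in Puiseux series in $y$. Then $\theta_1(F)-\theta_2(F)$ is nonzero and has positive order. Put $\lambda=\theta_1(c_1(X))-\theta_2(c_1(X))$. By Lemma~\ref{lem:characters},
\[
y\frac{d\lambda}{dy}=\theta_1(F)-\theta_2(F),\qquad\text{and hence}\qquad \lambda=\gamma\,y\frac{d\lambda}{dy}.
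\]
So $\lambda$ is nonzero, of some rational order $v>0$, and $\gamma|_{y=0}=1/v$. This contradicts \eqref{eq:gamma}, because $r\geq4$. The factor is therefore nonreduced, and Proposition~\ref{prop:generic} applies with $D=F$.
\end{proof}

The last argument is an analogue, over a curve, of the non-splitting statement in \cite[Thm.~B]{CKPZ}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The conic bundle and a birational map $X\dashrightarrow\PP^3$ are defined over a finitely generated subfield of $k$. So we may assume that $k\subset\C$. The surface $S$ is $k$-unirational. Hence it is geometrically rational, and its smooth projective models have $k$-points. Replace $S$ by a minimal model, and $X$ by a smooth projective model on which $f$ is a morphism. Theorem~\ref{thm:criterion} gives $K_S^2\geq5$. A minimal geometrically rational surface with $K_S^2\geq5$ and a $k$-point is $k$-rational \cite[\S4]{Isk96}.
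\end{proof}

\section{Applications}\label{sec:applications}

In this section $k$ is any field of characteristic zero.

\subsection{Fibrations and quotients}

\begin{corollary}\label{cor:mori}
Let $X$ be a $k$-rational threefold, and let $X\dashrightarrow B$ be a dominant map whose geometric generic fiber is irreducible and rationally connected. Then $B$ is $k$-rational. In particular, every Mori fiber space birational to $\PP^3_k$ has a $k$-rational base.
\end{corollary}
\begin{proof}
If $\dim B=1$, use L\"uroth's theorem. If $\dim B=2$, the generic fiber has genus zero, and Theorem~\ref{thm:main} applies. The other cases are trivial.
\end{proof}

\begin{corollary}
If a connected linear algebraic $k$-group $G$ acts rationally on a $k$-rational threefold $X$, then $k(X)^G$ is purely transcendental over $k$.
\end{corollary}
\begin{proof}
By Rosenlicht's theorem, the geometric generic fiber of the rational quotient is birational to an orbit. It is thus irreducible and unirational, and Corollary~\ref{cor:mori} applies.
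\end{proof}

This includes anisotropic tori, for which the quotient map need not have a rational section.

\subsection{Examples}

\begin{example}[Conic bundles over a stably rational surface]\label{ex:chatelet}
The surface $S$ given by $y^2+3z^2=x^3-2$ is stably rational over $\Q$, but not rational \cite{BCSS}. By Theorem~\ref{thm:main}, the threefold
\[
y^2+3z^2=x^3-2,\qquad u^2-av^2=b
\]
is irrational over $\Q$ for all $a,b\in\Q(S)^\times$.
\end{example}

\begin{example}[Intersections of two quadrics]
Let $a\in k$ be a nonsquare. Let $P_1,P_2\in k[x]$ be coprime quadratic polynomials that are irreducible over $k(\sqrt a)$, and let $X$ be given by
\[
u_1^2-av_1^2=P_1(x),\qquad u_2^2-av_2^2=P_2(x).
\]
Setting $y+z\sqrt a=(u_1+v_1\sqrt a)(u_2+v_2\sqrt a)$ makes $X$ a conic bundle over the Ch\^atelet surface $y^2-az^2=P_1P_2$. This surface is irrational, because of the nonconstant unramified Brauer class $(a,P_1)$. That class vanishes on $X$. Nevertheless, $X$ is irrational over $k$ by Theorem~\ref{thm:main}.
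\end{example}

\begin{example}[Sharpness]\label{ex:sharp}
Let $S$ be as in Example~\ref{ex:chatelet}. The fourfold $S\times\PP^1\times\PP^1$ is rational over $\Q$ by \cite{SB}. It is a conic bundle over $S\times\PP^1$, which is irrational by Theorem~\ref{thm:main}. So the Question has a negative answer for $n=4$.

Now restrict the resulting map $\PP^4\dashrightarrow S$ to a general hyperplane. By Bertini's theorem, this gives a dominant map $\PP^3\dashrightarrow S$ whose generic fiber is a geometrically integral curve. So the hypothesis of genus zero cannot be removed from Theorem~\ref{thm:main}.
\end{example}

\appendix

\section{Persistence along a divisor direction}\label{app}

We keep the notation of Section~\ref{sec:basics}. In \cite{CCKKM}, a point of the small locus is shown to be generic when the Euler field generates the quantum algebra there. Theorem~\ref{thm:criterion} needs a version for a single factor in which a divisor class is the generator, since the Euler field may act as a scalar when $r=4$.

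\begin{lemma}\label{lem:characters}
Let $\Lambda_W\to K$ be a homomorphism to an algebraically closed field. Let $a\in H_k(W)$, and let $\partial$ be a derivation of $K$ compatible with $\partial_a$. Then every character $\theta$ of the algebra $H_k(W)\otimes K$ satisfies
\[
\partial\bigl(\theta(\Eu)\bigr)=\theta(a).
\]
\end{lemma}
\begin{proof}
Let $P$ be the projector onto the local factor of $\theta$, and let $m$ be its rank. Then $m\theta(\Eu)=\tr(P\,\Eu\star)$. The matrix $\partial P$ is off-diagonal with respect to $P$, so $\tr(\partial P\cdot\Eu\star)=0$. Also $\tr(P[a\star,\Gr])=0$, because $P$ commutes with $a\star$. By \eqref{eq:flat}, the derivative of the trace is $\tr(P\,a\star)=m\theta(a)$.
\end{proof}

\begin{proposition}\label{prop:generic}
Let $\omega,D_1,\dots,D_l\in H_k(W)$ be divisor classes, with $\omega$ ample. Suppose that
\[
q^d\longmapsto T^{\omega\cdot d}x_1^{D_1\cdot d}\cdots x_l^{D_l\cdot d}
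\]
defines a homomorphism $\iota\colon\Q[[q]]\to K:=\Bbbk((x_1))\cdots((x_l))$, and put $D=D_l$. Let $e$ be an idempotent of the small quantum algebra $H_k(W)\otimes K$. Assume that its factor is nonreduced, has basis $e$, $e\star D$, and kills $\rH^\odd(W)$. Then $W$ has a generic factor of type $(2,0)$.
\end{proposition}
\begin{proof}
Let $t=(t_a)$ be coordinates for a homogeneous basis of all of $H_k(W)$, and let $\sigma$ be the degree-two part of $\sum t_aa$. Map $\Lambda_W$ to $K[[t]]$ by $q^d\mapsto\iota(q^d)\exp(\sigma\cdot d)$. This map is injective, because only finitely many $d$ have a given $\omega$-degree and their exponentials are linearly independent. We may therefore compute generic factors over an algebraic closure of the fraction field of $K[[t]]$. The derivation $\partial/\partial t_a$ is compatible with $\partial_a$. The derivation $\partial=x_l\,\partial/\partial x_l$, acting on coefficients, is compatible with $\partial_D$.

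Lift $e$ to $K[[t]]$. Its factor is free with basis $e$, $e\star D$, and still kills $\rH^\odd(W)$. Write $e\star a=\alpha_ae+\gamma_a\,e\star D$ with $\alpha_a,\gamma_a\in K[[t]]$. Suppose that the factor has two distinct characters $\theta_1,\theta_2$, and put $\lambda=\theta_1(\Eu)-\theta_2(\Eu)$. The discriminant $\lambda^2$ lies in $K[[t]]$ and vanishes at $t=0$. By Lemma~\ref{lem:characters},
\[
\partial\lambda=\theta_1(D)-\theta_2(D)\neq0,\qquad
\frac{\partial(\lambda^2)}{\partial t_a}=\gamma_a\,\partial(\lambda^2)\quad\text{for all }a .
\]
So $\lambda^2$ is a nonzero series of positive order in $t$. Some partial derivative lowers this order, while $\partial$ does not. This is a contradiction.

Thus the factor is generically local, of dimension two. By Lemma~\ref{lem:characters}, a character is determined by its value on $\Eu$. The factor is therefore a whole generalized eigenspace of $\Eu\star$, and its type is $(2,0)$.
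\end{proof}

\begin{thebibliography}{CCKKM26}

\bibitem[AKMW02]{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki and J.~W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem[BCSS85]{BCSS} A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and P.~Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. \textbf{121} (1985), 283--318.

\bibitem[BW20]{BW} O.~Benoist and O.~Wittenberg, \emph{The Clemens--Griffiths method over non-closed fields}, Algebr. Geom. \textbf{7} (2020), 696--721.

\bibitem[CCKKM26]{CCKKM} L.~Carazolli, L.~F.~Cavenaghi, L.~Katzarkov, M.~Kontsevich and P.~A.~M.~Martins, \emph{A quantum connection approach to rationality}, arXiv:2610.06669.

\bibitem[CKPZ26]{CKPZ} L.~F.~Cavenaghi, L.~Katzarkov, D.~Pomerleano and Z.~Zhang, \emph{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

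\bibitem[CG97]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[FJSVV24]{FJSVV} S.~Frei, L.~Ji, S.~Sankar, B.~Viray and I.~Vogt, \emph{Curve classes on conic bundle threefolds and applications to rationality}, Algebr. Geom. \textbf{11} (2024), 421--459.

\bibitem[GX26]{GX} T.~Gong and S.~Xu, \emph{Irrationality of the first stabilization of a complex smooth cubic threefold}, arXiv:2609.21642.

\bibitem[GP98]{GP} L.~G\"ottsche and R.~Pandharipande, \emph{The quantum cohomology of blow-ups of $\PP^2$ and enumerative geometry}, J. Differential Geom. \textbf{48} (1998), 61--90.

\bibitem[Iri23]{Iri} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[Iri26]{Iri2} H.~Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.

\bibitem[IK23]{IK} H.~Iritani and Y.~Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

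\bibitem[Isk79]{Isk79} V.~A.~Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 19--43.

\bibitem[Isk96]{Isk96} V.~A.~Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys \textbf{51} (1996), 585--652.

\bibitem[KKPY25]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Kol96]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Sei97]{Sei} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. \textbf{7} (1997), 1046--1095.

\bibitem[She04]{SB} N.~I.~Shepherd-Barron, \emph{Stably rational irrational varieties}, in: The Fano Conference, Univ. Torino, 2004, 693--700.

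\bibitem[TZ26]{TZ} Yu.~Tschinkel and Z.~Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\end{thebibliography}

\end{document}
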